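\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Data on disjoint sets]{The Gel'fand-Calder\'on inverse problem with data on disjoint parts of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, in every dimension, that a smooth potential on a domain with connected boundary is determined by Dirichlet data on an arbitrary open set and Neumann data on the complementary set. More generally, disjoint patches which touch at one point determine the local Dirichlet-to-Neumann map. For simply connected planar domains we find all pairs of sets which give uniqueness; for any other pair, no potential is determined.
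\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$ with nonempty boundary, and let $v\in C^\infty(M)$. The main example is the closure of a smooth bounded domain $D\subset\R^n$ with the Euclidean metric. All functions are real-valued, and the Dirichlet problem
\begin{equation}\label{equa}
Lu:=-\Delta_g u+vu=0\ \text{ in } M,\qquad u|_{\partial M}=f,
\end{equation}
is always supposed to be uniquely solvable. We write $u_f$ for its solution. Fix a smooth positive measure $d\sigma$ on $\partial M$, independent of $g$. The Dirichlet-to-Neumann map is
\begin{equation}\label{dn}
\Phi f=\cN u_f,\qquad \cN u=\frac{dS_g}{d\sigma}\,\frac{\partial u}{\partial\nu}\Big|_{\partial M},
\end{equation}
where $\nu$ is the outer unit normal and $dS_g$ is the induced surface measure.

The Gel'fand-Calder\'on problem asks to find $v$, or $g$ up to a change of variables, from $\Phi$. In a transmission experiment the sources and the detectors occupy different places, and only one block of $\Phi$ is measured. Given nonempty open sets $\Gamma_+,\Gamma_-\subset\partial M$, we say that $(g_1,v_1)$ and $(g_2,v_2)$ have the same data if
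\begin{equation}\label{data}
\Phi_1f=\Phi_2f\ \text{ on }\Gamma_-\qquad\text{for all } f\in C_c^\infty(\Gamma_+).
\end{equation}
We study the question: for which pairs $\Gamma_+,\Gamma_-$ do these data determine the medium?
\smallskip

For Euclidean domains, $\Phi_1=\Phi_2$ implies $v_1=v_2$. This was proved in \cite{SU}, \cite{N} for $n\ge3$ and in \cite{B} for $n=2$; Novikov and Santacesaria \cite{NS} turned the planar result into a logarithmic stability estimate. For $\Gamma_+=\Gamma_-$ arbitrary, \eqref{data} implies $v_1=v_2$ on planar domains \cite{IUY1} and on oriented surfaces with a known metric \cite{GT}. For $n\ge3$, partial data theorems under geometric conditions were obtained in \cite{BU}, \cite{KSU}, \cite{I}; see the survey \cite{KS}. The recent preprint \cite{O} shows that if $n\ge3$, $v_1=v_2=0$ and \eqref{data} holds with $\Gamma_+=\Gamma_-=\Gamma$, then $g_2=F^*g_1$ for a diffeomorphism $F$ which is the identity on $\Gamma$. In all these results $\Gamma_+$ and $\Gamma_-$ overlap.

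Much less is known for disjoint sets, unless the coefficients are given near the boundary, where one can use Runge approximation as in \cite{AU}. In the plane, uniqueness holds for four interlacing arcs \cite{IUY2}. On the negative side, Daud\'e, Kamran and Nicoleau \cite{DKN1}, \cite{DKN2} found counterexamples on cylinders, with $\Gamma_+$ and $\Gamma_-$ at opposite ends, and a conformal gauge invariance which is present when $\Gamma_+\cup\Gamma_-$ is not dense.

Our first result says that the overlap is not needed.

\begin{theo}\label{main}
Suppose that $\partial M$ is connected. Let $\Gamma_+\subset\partial M$ be any open set which is neither empty nor dense, and let $\Gamma_-=\partial M\setminus\overline{\Gamma_+}$. If \eqref{data} holds, then $\Phi_1-\Phi_2$ is the multiplication by a smooth function. If in addition $g_1=g_2$, or $v_1=v_2=0$, then $\Phi_1=\Phi_2$.
\end{theo}

It is a consequence of the following statement, in which both sets may be arbitrarily small and may have a single point of contact.

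\begin{theo}\label{touch}
Let $\Gamma_+,\Gamma_-$ be disjoint, and let $A$ be a connected component of $\Gamma_-$ such that $\overline A\cap\overline{\Gamma_+}\ne\emptyset$. If \eqref{data} holds, then there is $a\in C^\infty(A)$ such that
\begin{equation}\label{local}
(\Phi_1-\Phi_2)f=af\ \text{ on }A\qquad\text{for all } f\in C_c^\infty(\Gamma_+\cup\Gamma_-).
\end{equation}
The function $a$ vanishes on every open subset of $A$ on which $g_1$ and $g_2$ induce the same first and second fundamental forms.
\end{theo}

The function $a$ accounts for the gauge of \cite{DKN2}. Indeed, if $n\ge3$, $v=0$ and $w>0$ is harmonic with $w=1$ on $\Gamma_+\cup\Gamma_-$, then replacing $g$ by $w^{4/(n-2)}g$ changes $\Phi f$ on $\Gamma_+\cup\Gamma_-$ by $-(\cN w)f$, for $f$ as in \eqref{local}.

Combining these theorems with the results recalled above, we get:

\begin{cor}\label{cor}
Assume \eqref{data}.
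\begin{itemize}
\item[(a)] If $M=\overline D\subset\R^n$, $n\ge2$, both metrics are Euclidean, $\partial D$ is connected and $\Gamma_-=\partial D\setminus\overline{\Gamma_+}$, then $v_1=v_2$.
\item[(b)] If $M$ is an oriented surface, $g_1=g_2$, $\Gamma_-$ is connected and $\overline{\Gamma_+}\cap\overline{\Gamma_-}\neq\emptyset$, then $v_1=v_2$.
\item[(c)] Let $n\ge3$ and $v_1=v_2=0$. In the setting of Theorem \ref{main}, $g_2=F^*g_1$ with $F$ a diffeomorphism fixing $\partial M$ pointwise. In the setting of Theorem \ref{touch}, if the two fundamental forms agree on a nonempty open set $A'\subset A$, then $g_2=F^*g_1$ with $F$ fixing $A'$ pointwise.
\end{itemize}
\end{cor}

Part (c) is the only statement of this paper which depends on the preprint \cite{O}. To our knowledge, part (a) is the first uniqueness theorem with disjoint data for general smooth potentials on bounded domains of dimension $n\ge3$. It is sharp: in a ball, two complementary hemispheres determine $v$, and they no longer do so once an arbitrarily thin equatorial band is removed (Proposition \ref{ball}).

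For simply connected planar domains we can answer the question completely.

\begin{theo}\label{plane}
Let $D\subset\R^2$ be a smooth bounded simply connected domain, with the Euclidean metric, and let $\Gamma_+,\Gamma_-\subset\partial D$ be arbitrary nonempty open sets.
\begin{itemize}
\item[(i)] Suppose that $\Gamma_+$ and $\Gamma_-$ lie in two disjoint closed arcs. Then, for every $N\in\N$, every $v\in C^\infty(\overline D)$ belongs to a smooth $N$-parameter family of distinct smooth potentials which all have the same data.
\item[(ii)] In every other case, \eqref{data} implies $v_1=v_2$ for $v_1,v_2\in C^\infty(\overline D)$.
\end{itemize}
\end{theo}

The new points here are (i) and the case of touching sets in (ii); interlacing sets were treated in \cite{IUY2}.

The proof of Theorem \ref{touch} uses no complex geometrical optics. We show that the Taylor polynomial of order $k$ of a solution at a boundary point can be reproduced by a source in $\Gamma_+$ of size $C^k$. On the other hand, a solution vanishing to order $k$ gains a factor $(C\rho)^k$ at distance $\rho$. For small $\rho$ the gain wins, for both equations at once, and $\Phi_1-\Phi_2$ acquires a unique continuation property.

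This balance between exponential cost and geometric decay is classical for separately analytic functions \cite{Si}. A related continuation of separately harmonic functions is central in \cite{O}. The hypothesis of touching sets, and the use of Taylor series at the contact point, appear in the work of Lassas and Oksanen \cite{LO} on the wave equation. Theorem \ref{plane}(i) is based on the Moutard transformation.
\smallskip

Section \ref{sec6} also shows that in Theorem \ref{touch} smoothness cannot be replaced by any finite regularity, and that touching arcs admit no stability estimate of the type in \cite{NS}. We do not settle the case of disjoint closures for general domains of dimension $n\ge3$, or for multiply connected planar domains.

\section{Multipole solutions}\label{sec2}

Here we fix the notation and introduce the singular solutions on which the proof is based. Sections \ref{sec2}, \ref{sec3} and \ref{sec5} concern a single operator $L$.
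\smallskip

Let $G(x,y)=G(y,x)$ be the Dirichlet Green function of $L$. It is smooth on $M\times M$ off the diagonal, and (see \cite{Kr})
\begin{equation}\label{green}
|\nabla_x^i\nabla_y^jG(x,y)|\le C_{ij}\,\mathrm{dist}(x,y)^{2-n-i-j},\qquad i+j\ge1.
\end{equation}
We have $u_f(x)=-\int_{\partial M}\cN_yG(x,y)f(y)\,d\sigma(y)$. The operator $\Phi$ is symmetric with respect to $d\sigma$, and its kernel off the diagonal is the smooth function $-\cN_x\cN_yG(x,y)$. It is a classical pseudodifferential operator of order one. The terms of order $1$ and $0$ of its symbol depend only on the first and second fundamental forms of $\partial M$, and not on $v$ (see \cite{LU}).

Fix $p\in\partial M$. Take boundary normal coordinates $x=(x',x_n)$, $x_n\ge0$, centred at $p$, so that
\begin{equation}\label{coord}
g^{nn}=1,\qquad g^{nj}=0\ \ (j<n),\qquad g^{ij}(0)=\delta^{ij}.
\end{equation}
For small $r$ we put
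\begin{align*}
B_r&=\{|x|<r,\ x_n\ge0\},\\
\cS_r&=\{u\in C^\infty(B_r)\cap L^2(B_r):\ Lu=0,\ u=0\text{ for }x_n=0\}.
\end{align*}
The set $B_r$ is open in $M$; functions in $C_c^\infty(B_r)$ need not vanish on $\partial M$. A smooth function \emph{vanishes to order $k$} at $p$ if its derivatives of order $<k$ vanish at $p$. It is \emph{flat} at $p$ if this is true for all $k$. A smooth function which is zero on an open set is flat at each point of the closure of that set.

Let $\cD_k$ be the finite-dimensional space of distributions on $\partial M$ of order $<k$ supported at $p$. For $\mu\in\cD_k$ we define the multipole solution
\begin{equation}\label{multi}
w_\mu(x)=-\langle\mu,\cN_yG(x,\cdot)\rangle,\qquad x\in M\setminus\{p\}.
\end{equation}
It is smooth and solves $Lw_\mu=0$ in $M\setminus\{p\}$. On $\partial M\setminus\{p\}$ it satisfies $w_\mu=0$ and $\cN w_\mu=\Phi\mu$. By \eqref{green},
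\begin{equation}\label{pole}
|w_\mu|+|x||\nabla w_\mu|=O(|x|^{2-n-k})\qquad\text{as }x\to0.
\end{equation}
We shall use the two identities
\begin{align}
\langle\mu,\Phi f\rangle&=\int_{\partial M}f\,\Phi\mu\,d\sigma, && f\in C_c^\infty(\partial M\setminus\{p\}),\label{id1}\\
\langle\mu,\cN u\rangle&=-\int_Mw_\mu\,[L,\chi]u\,dV_g, && u\in\cS_r,\label{id2}
\end{align}
where $\chi\in C_c^\infty(B_r)$ equals $1$ near $p$. The first one is the symmetry of $\Phi$. The second one follows from $\chi u=\int_MG(\cdot,x)[L,\chi]u(x)\,dV_g(x)$, since $[L,\chi]u$ vanishes near $p$.

\section{Estimates for zeros and poles}\label{sec3}

The four lemmata below are proved in section \ref{sec5}. The essential point in each of them is that the constants do not depend on $\tau$ or on $k$.
\smallskip

Let $\psi_\pm(x)=\pm\log|x|+|x|^{1/2}$.

\begin{lem}\label{lem1}
There are $r_0\in(0,1)$, $k_0\in\N$ and $C>0$ with the following property, for either sign. Let $\tau\ge k_0$, and let $u\in C^\infty(B_{r_0}\setminus\{0\})$ vanish for $x_n=0$ and for $|x|$ close to $r_0$. If
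\begin{equation}\label{decay}
e^{\tau\psi_\pm}\big(|u|+|x||\nabla u|\big)=O(|x|)\qquad\text{as }x\to0,
\end{equation}
then
\begin{equation}\label{carl}
\|e^{\tau\psi_\pm}u\|_{L^2(B_{r_0})}\le C\,\big\||x|\,e^{\tau\psi_\pm}Lu\big\|_{L^2(B_{r_0})}.
\end{equation}
\end{lem}

Carleman estimates with such convexified weights are well known (see \cite{H}, \cite{KT}). We include a proof because we need both signs, at a boundary point. The sign $-$ controls zeros:

\begin{lem}\label{lem2}
Let $0<r\le r_0$. There is $C>0$ such that, if $k\ge k_0$, $u\in\cS_r$ and $\cN u$ vanishes to order $k$ at $p$, then
\begin{equation}\label{zero}
\|u\|_{L^2(B_\rho)}\le(C\rho)^k\|u\|_{L^2(B_r)},\qquad 0<\rho\le r/2.
\end{equation}
\end{lem}

The sign $+$ controls poles. In the next two statements $\zeta\in C^\infty(\partial M)$ is not identically zero, and $0<r\le r_0$ is such that $\overline{B_r}\cap\supp\zeta=\emptyset$.

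\begin{lem}\label{lem3}
There is $C>0$ such that, for all $k\ge k_0$ and $\mu\in\cD_k$,
\begin{equation}\label{obs}
\|w_\mu\|_{L^2(B_r\setminus B_{r/2})}\le C^k\|\zeta\,\Phi\mu\|_{L^2(\partial M)}.
\end{equation}
\end{lem}

\begin{lem}\label{lem4}
There is $C>0$ with the following property. For every $u\in\cS_r$ and $k\ge k_0$ there is $f_k\in C^\infty(\partial M)$, supported in $\supp\zeta$, such that $\cN u-\Phi f_k$ vanishes to order $k$ at $p$ and
\begin{equation}\label{cost}
\|f_k\|_{L^2(\partial M)}\le C^k\|u\|_{L^2(B_r)}.
\end{equation}
\end{lem}

\section{Proof of Theorems \ref{main} and \ref{touch}}\label{sec4}

Put $E=\Phi_1-\Phi_2$ and let $E(x,y)$ be its kernel, which is symmetric and smooth for $x\ne y$. By symmetry, \eqref{data} also holds with $\Gamma_+$ and $\Gamma_-$ interchanged. The main step is the following unique continuation property.

\begin{prop}\label{key}
Assume \eqref{data}. Let $p\in\overline{\Gamma_-}$ and let $K\subset\partial M\setminus\{p\}$ be compact. There is a neighbourhood $V$ of $p$ in $\partial M$ such that, if $h\in C^\infty(\partial M)$ is supported in $K$ and $Eh$ is flat at $p$, then $Eh=0$ on $\Gamma_-\cap V$.
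\end{prop}

\begin{proof}
Let $u_f^j$ and $B_r^j$ denote the solutions and the half-balls at $p$ associated with $(g_j,v_j)$, $j=1,2$. Choose a nonzero $\zeta\in C_c^\infty(\Gamma_+\setminus\{p\})$. Fix $r$ so small that the lemmata of section \ref{sec3} apply to both operators and the closures of $B^1_r$ and $B^2_r$ do not meet $K\cup\supp\zeta$. If $f$ is supported in $K\cup\supp\zeta$, then $u^j_f$ vanishes on $B_r^j\cap\partial M$ and, by \eqref{green},
\begin{equation}\label{far}
\|u_f^j\|_{L^2(B_r^j)}\le C\|f\|_{L^2(\partial M)}.
\end{equation}

We apply Lemma \ref{lem4} to the second operator and to $u=u_h^2$. This gives $f_k\in C_c^\infty(\Gamma_+)$, supported in $\supp\zeta$, such that
\[
\Phi_2(h-f_k)\ \text{ vanishes to order $k$ at }p,\qquad \|h-f_k\|_{L^2}\le C^k\|h\|_{L^2}.
\]
By \eqref{data}, $Ef_k=0$ on $\Gamma_-$, so $Ef_k$ is flat at $p$. By assumption $Eh$ is flat at $p$ too. Therefore
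\[
\Phi_1(h-f_k)=\Phi_2(h-f_k)+Eh-Ef_k
\]
also vanishes to order $k$ at $p$. Lemma \ref{lem2} and \eqref{far} now give, for both equations,
\[
\|u^j_{h-f_k}\|_{L^2(B^j_\rho)}\le(C_1\rho)^k\|h\|_{L^2},\qquad j=1,2,\quad 0<\rho\le r/2,
\]
where $C_1$ is independent of $k$, $\rho$ and $h$.

Fix $\rho$ with $C_1\rho<1$ and let $V=B^1_{\rho/2}\cap B^2_{\rho/2}\cap\partial M$. By elliptic regularity up to the boundary, $\Phi_j(h-f_k)\to0$ uniformly on $V$ as $k\to\infty$, for $j=1,2$. Hence $Ef_k\to Eh$ on $V$. Since $Ef_k=0$ on $\Gamma_-$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{touch}]
Let $p\in\overline A\cap\overline{\Gamma_+}$. The sets $\Gamma_\pm$ are open and disjoint, so $p\notin\Gamma_-$. Take $h\in C_c^\infty(\Gamma_-)$. By the symmetric form of \eqref{data} we have $Eh=0$ on $\Gamma_+$, and thus $Eh$ is flat at $p$. By Proposition \ref{key}, $Eh=0$ on $\Gamma_-\cap V$ for some neighbourhood $V$ of $p$.

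The set of points of $A\setminus\supp h$ at which $Eh$ is flat is relatively closed. It is also open, by Proposition \ref{key} applied at these points. Consequently
\begin{equation}\label{prop}
\begin{gathered}
Eh=0\ \text{ on every connected subset of }A\setminus\supp h\\
\text{which has $p$ in its closure.}
\end{gathered}
\end{equation}
We claim that
\begin{equation}\label{offdiag}
E(x,y)=0\qquad\text{for }x\in A,\ \ y\in\Gamma_+\cup\Gamma_-,\ \ x\ne y.
\end{equation}
For $y\in\Gamma_+$ this is \eqref{data}. For $y\in\Gamma_-$ we use \eqref{prop}, with $h$ an arbitrary function supported in a small closed ball $K$ of $\partial M$ around $y$. If $y\notin A$, or if $y\in A$ and $n\ge3$, the set $A\setminus K$ is connected and has $p$ in its closure, and the claim follows. If $y\in A$ and $n=2$, then $A$ is an open arc with an endpoint at $p$. In this case \eqref{prop} gives $E(x,y)=0$ when $x$ lies between that endpoint and $y$, and the symmetry of the kernel gives the remaining pairs.

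By \eqref{offdiag}, $E$ acts on $A$ as a local operator. A local pseudodifferential operator of order at most one is a differential operator of order at most one. Transposition changes the sign of its first order part, and $E$ is symmetric. So $E$ acts on $A$ as the multiplication by a smooth function $a$, and \eqref{local} follows. On an open set where the two fundamental forms agree, $E$ has order $-1$, which forces $a=0$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By continuity of the kernel off the diagonal, \eqref{data} remains true if $\Gamma_+$ is replaced by the interior of its closure. After this replacement each of the sets $\Gamma_\pm$ is the complement of the closure of the other. Since $\partial M$ is connected, every component of $\Gamma_-$ has a boundary point, and this point lies in $\overline{\Gamma_+}$. The same is true with the signs interchanged.

Thus \eqref{offdiag} holds for every component $A$ of $\Gamma_-$ and of $\Gamma_+$. As $\Gamma_+\cup\Gamma_-$ is dense, $E(x,y)=0$ for all $x\ne y$ in $\partial M$. As in the preceding proof, $E$ is the multiplication by some $a\in C^\infty(\partial M)$. If $g_1=g_2$, then $E$ has order $-1$ and $a=0$. If $v_1=v_2=0$, then $a=E1=0$.
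\end{proof}

Corollary \ref{cor}(a) follows from Theorem \ref{main} and \cite{SU}, \cite{N}, \cite{B}. In (b), either the two sets overlap, or Theorem \ref{touch} applies with $A=\Gamma_-$ and $a=0$; in both cases \cite{GT} gives the result. Part (c) follows from the two theorems and \cite{O}.

\section{Proofs of the Lemmata}\label{sec5}

\begin{proof}[Proof of Lemma \ref{lem1}]
Multiplying $u$ by a cut-off at distance $\varepsilon$ from the origin produces, by \eqref{decay}, an error $O(\varepsilon^{n/2})$ on the right side of \eqref{carl}. So we may suppose that $u$ vanishes near $0$.

Write $x=e^t\theta$ and $t_0=\log r_0<0$. We work on the half-cylinder $Z=(-\infty,t_0)\times S^{n-1}_+$ with the product metric. In this proof, gradients, divergences, integrals and norms are those of $Z$.

We regard the matrix $(g^{ij})$ as a symmetric endomorphism $Q$ of $TZ$, and we put $X=Q\nabla t$. By \eqref{coord}, the tensors $Q-I$, $\nabla Q$, $X-\partial_t$ and $\nabla X$ are $O(e^t)$, and $X$ is tangent to the lateral boundary $\{x_n=0\}$. Let
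\[
\kappa=\tfrac{n-2}2,\qquad\varphi(t)=\tau(\pm t+e^{t/2}),\qquad w=e^{\varphi+\kappa t}u.
\]
Then $\tau/2\le|\varphi'|\le2\tau$, $\varphi''=\frac\tau4e^{t/2}$ and $\varphi'''=\varphi''/2$. A direct computation gives
\begin{equation}\label{conj}
-e^{\varphi+(\kappa+2)t}Lu=P_1w+P_2w+R,
\end{equation}
where
\begin{gather*}
P_1w=\dv(Q\nabla w)+\big((\varphi')^2Xt-\kappa^2\big)w,\qquad
P_2w=-2\varphi'Xw-\varphi''w,\\
|R|\le Ce^t(|\nabla w|+\tau|w|).
\end{gather*}
Set
\[
\cE=\int\varphi''\big(|\nabla w|^2+\tau^2w^2\big),\qquad\delta=e^{t_0/2}+\tau^{-1}.
\]
Note that $\tau e^t\le4\delta\varphi''$ and $\int|\varphi'''wXw|\le C\delta\cE$.

We integrate by parts. No boundary terms arise, because $X$ is tangent to the lateral boundary and $w=Xw=0$ there. Using
$2Q\nabla w\cdot\nabla(Xw)=X(Q\nabla w\cdot\nabla w)+O(e^t)|\nabla w|^2$, we find
\begin{align}
\int\dv(Q\nabla w)(-2\varphi'Xw)&=\int\varphi''\big(2(Xw)^2-Q\nabla w\cdot\nabla w\big)+O(\delta\cE),\label{c1}\\
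\int\dv(Q\nabla w)(-\varphi''w)&=\int\varphi''\,Q\nabla w\cdot\nabla w+O(\delta\cE),\label{c2}\\
\int\big((\varphi')^2Xt-\kappa^2\big)w\,P_2w&=2\int(\varphi')^2\varphi''w^2+O(\delta\cE).\label{c3}
\end{align}
The sum of \eqref{c1}--\eqref{c3} yields
\begin{equation}\label{c4}
\int P_1w\,P_2w\ge\frac12\int\tau^2\varphi''w^2-C\delta\cE.
\end{equation}
Next, \eqref{c2} can be written as
\[
\int\varphi''Q\nabla w\cdot\nabla w=-\int\varphi''w\,P_1w+\int\varphi''\big((\varphi')^2Xt-\kappa^2\big)w^2+O(\delta\cE).
\]
Since $\|\varphi''w\|^2\le\delta\cE$, we obtain for small $\delta$
\begin{equation}\label{c5}
\cE\le C\Big(\|P_1w\|^2+\int\tau^2\varphi''w^2\Big).
\end{equation}
By \eqref{c4} and \eqref{c5}, if $\delta$ is small enough,
\[
\|P_1w+P_2w\|^2\ge\|P_1w\|^2+2\int P_1w\,P_2w\ge c\,\cE.
\]
Moreover $\|R\|^2\le C\delta\cE$. Choosing $r_0$ small and $k_0$ large, we conclude from \eqref{conj} that
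\[
\int e^{t/2}w^2\le4\cE\le C\int e^{2\varphi+(n+2)t}(Lu)^2.
\]
As $dt\,d\theta=|x|^{-n}dx$, the left side is $\int e^{2\varphi}|x|^{-3/2}u^2\,dx$, and the last integral is $\int e^{2\varphi}|x|^2(Lu)^2\,dx$. This implies \eqref{carl}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
We first check that
\begin{equation}\label{taylor}
|u|+|x||\nabla u|=O(|x|^{k+1}).
\end{equation}
Otherwise the first nonzero homogeneous term $P$ of the Taylor series of $u$ has degree $d\le k$. By the equation and \eqref{coord}, $P$ is harmonic. It vanishes for $x_n=0$, and so does $\partial_nP$, because $d-1<k$. Hence $P=0$, a contradiction.

Let $\chi\in C_c^\infty(B_{3r/4})$ equal $1$ on $B_{2r/3}$. By \eqref{taylor} we may apply Lemma \ref{lem1} to $\chi u$, with the sign $-$ and $\tau=k$. We have $e^{k\psi_-}\ge\rho^{-k}$ on $B_\rho$, and $e^{k\psi_-}\le C^k$ on the support of $L(\chi u)=[L,\chi]u$. Therefore
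\[
\rho^{-k}\|u\|_{L^2(B_\rho)}\le C^k\|u\|_{H^1(B_{3r/4})},
\]
and Caccioppoli's inequality gives \eqref{zero}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem3}]
We use the standard H\"older estimate for the Cauchy problem, which results from the local interpolation inequalities of \cite[Section 3]{LR}. Let $\Omega\subset M$ be open and connected, let $K\subset\Omega$ be compact (it may meet $\partial M$), and let $\Gamma\subset\Omega\cap\partial M$ be open and nonempty. Then there are $C>0$ and $\vartheta\in(0,1)$ such that
\begin{equation}\label{interp}
\|w\|_{L^2(K)}\le C\|\cN w\|_{L^2(\Gamma)}^\vartheta\|w\|_{H^1(\Omega)}^{1-\vartheta}
\end{equation}
for all smooth solutions of $Lw=0$ in $\Omega$ which vanish on $\Omega\cap\partial M$.

Write $w=w_\mu$ and $Y=\|w\|_{L^2(B_r\setminus B_{r/2})}$, and let $\chi$ be as in the preceding proof. By \eqref{pole} we may apply Lemma \ref{lem1} to $\chi w$, with the sign $+$ and $\tau=k+n$. For $r/16\le|x|\le r$ the weight lies between $C^{-k}$ and $C^k$. Together with Caccioppoli's inequality, this gives
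\begin{equation}\label{doub}
\|w\|_{L^2(B_{r/2}\setminus B_{r/16})}\le C^kY.
\end{equation}

Let $\eta\in C^\infty(M)$ vanish on $B_{r/8}$ and equal $1$ outside $B_{r/4}$. Then $\eta w=0$ on $\partial M$ and $L(\eta w)=[L,\eta]w$. Put $\Omega=M\setminus\overline{B_{r/4}}$, which is connected. The solvability of the Dirichlet problem on $M$, Caccioppoli's inequality and \eqref{doub} imply
\begin{equation}\label{glob}
\|w\|_{H^1(\Omega)}\le C\|w\|_{L^2(B_{r/2}\setminus B_{r/16})}\le C^kY.
\end{equation}

We now use \eqref{interp}, taking for $K$ the closure of $B_r\setminus B_{r/2}$ and for $\Gamma$ an open set on which $|\zeta|$ is bounded below by a positive constant. Since $\cN w=\Phi\mu$ on $\Gamma$, \eqref{glob} gives
\[
Y\le C\|\zeta\,\Phi\mu\|_{L^2}^\vartheta\,(C^kY)^{1-\vartheta}.
\]
This is \eqref{obs}, with a larger constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem4}]
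We use \eqref{id2} with the same $\chi$, for which $[L,\chi]u$ is supported in $B_{3r/4}\setminus B_{r/2}$. By Caccioppoli's inequality and Lemma \ref{lem3},
\[
|\langle\mu,\cN u\rangle|\le C^k\|u\|_{L^2(B_r)}\|\zeta\,\Phi\mu\|_{L^2(\partial M)},\qquad\mu\in\cD_k.
\]
Thus $\zeta\,\Phi\mu\mapsto\langle\mu,\cN u\rangle$ is a well defined linear functional on the space $\zeta\,\Phi\cD_k$, which is finite-dimensional and consists of smooth functions. The functional is represented, in the $L^2$ inner product, by an element $h_k$ of this space, and $\|h_k\|_{L^2}\le C^k\|u\|_{L^2(B_r)}$.

Put $f_k=\zeta h_k$. Then \eqref{cost} holds and, by \eqref{id1},
\[
\langle\mu,\cN u\rangle=\int_{\partial M}f_k\,\Phi\mu\,d\sigma=\langle\mu,\Phi f_k\rangle,\qquad\mu\in\cD_k.
\]
This means that $\cN u-\Phi f_k$ vanishes to order $k$ at $p$.
\end{proof}

The use of a Carleman estimate to obtain \eqref{doub} is modelled on the doubling estimates of \cite{DF}. The duality in the last proof is that of quantitative Runge approximation; see \cite{RS}.

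\section{Separated sets and finite smoothness}\label{sec6}

We now prove Theorem \ref{plane} and show that the hypotheses of Theorem \ref{touch} are needed. Until Proposition \ref{ball}, $D$ is a smooth bounded simply connected planar domain and $\cN=\partial/\partial\nu$. We put $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{\alpha,\beta\}=\nabla\alpha\cdot\nabla^\perp\beta$.

If $\omega_1,\omega_2,u$ solve $\Delta u=vu$ in $D$, there are functions $S,S_1,S_2$, unique up to additive constants, such that
\begin{equation}\label{pot}
\nabla S=\omega_1\nabla^\perp\omega_2-\omega_2\nabla^\perp\omega_1,\qquad
\nabla S_i=\omega_i\nabla^\perp u-u\nabla^\perp\omega_i,
\end{equation}
because the right sides are curl-free. The next lemma is the classical formula for two successive Moutard transformations; see \cite{AN}, and see \cite{NT} for the action of Moutard transformations on Dirichlet-to-Neumann maps.

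\begin{lem}\label{mout}
Suppose that $S>0$, and let
\begin{equation}\label{tilde}
\tilde v=v-2\Delta\log S,\qquad\tilde u=u+\frac{\omega_1S_2-\omega_2S_1}{S}.
\end{equation}
Then $\Delta\tilde u=\tilde v\tilde u$.
\end{lem}

\begin{proof}
From \eqref{pot} we get $\Delta S=2\{\omega_1,\omega_2\}$, $\Delta S_i=2\{\omega_i,u\}$ and
\begin{gather*}
2\nabla\omega_i\cdot\nabla S=\omega_i\Delta S,\qquad
\omega_1\nabla S_2-\omega_2\nabla S_1=-u\nabla S,\\
2\nabla\omega_1\cdot\nabla S_2+\omega_1\Delta S_2-2\nabla\omega_2\cdot\nabla S_1-\omega_2\Delta S_1=-2u\Delta S.
\end{gather*}
The first of the displayed identities is equivalent to $(\Delta-\tilde v)(\omega_i/S)=0$. The other two then give
\[
(\Delta-\tilde v)(\tilde u-u)=-\frac{2u\Delta S}{S}+\frac{2u|\nabla S|^2}{S^2}=-2u\Delta\log S,
\]
while $(\Delta-\tilde v)u=2u\Delta\log S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}(i)]
Let $I_+\supset\Gamma_+$ and $I_-\supset\Gamma_-$ be disjoint closed arcs, and let $\Sigma_1,\Sigma_2$ be the two complementary open arcs. Take $\omega_i=u_{b_i}$, where $b_i\in C_c^\infty(\Sigma_i)$ and $b_2\ne0$ is fixed. Normalize $S$ to be $1$ at a fixed point, so that $S-1$ is linear in $b_1$. For small $b_1$ we have $S>0$ on $\overline D$, the potential $\tilde v$ of \eqref{tilde} is smooth, and its Dirichlet problem is uniquely solvable.

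Let $u=u_f$ with $f\in C_c^\infty(\Gamma_+)$. By \eqref{pot}, the derivative of $S_i$ along $\partial D$ is $\omega_i\partial_\nu u-u\partial_\nu\omega_i$, which vanishes where $\omega_i=u=0$. We can therefore choose the constants so that
\begin{equation}\label{norm}
S_1=0\ \text{ on }I_-\cup\Sigma_2,\qquad S_2=0\ \text{ on }I_-\cup\Sigma_1.
\end{equation}
Since $\omega_1=0$ on $\partial D\setminus\Sigma_1$ and $\omega_2=0$ on $\partial D\setminus\Sigma_2$, the products $\omega_1S_2$ and $\omega_2S_1$ vanish on all of $\partial D$. On $I_-$ both factors of each product vanish, so the gradients of the products vanish there too. Hence
\[
\tilde u=f\ \text{ on }\partial D,\qquad\partial_\nu\tilde u=\partial_\nu u\ \text{ on }I_-.
\]
By Lemma \ref{mout}, $\tilde v$ and $v$ have the same data.

The differential of the map $b_1\mapsto\tilde v$ at $b_1=0$ is $b_1\mapsto-4\{\omega_1,\omega_2\}$. On $\Sigma_1$ we have $\{\omega_1,\omega_2\}=b_1'\,\partial_\nu\omega_2$, where the prime is the tangential derivative. By uniqueness in the Cauchy problem, $\partial_\nu\omega_2$ does not vanish identically on any subarc of $\Sigma_1$. So the differential is injective. Restricting $b_1$ to a small ball in an $N$-dimensional subspace, we obtain the required family.
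\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}(ii)]
We use the following theorem of \cite{IUY2}. Let $J_1,\dots,J_4$ be open arcs of $\partial D$ with disjoint closures, in cyclic order. Then Dirichlet data supported in $J_1\cup J_3$ and the corresponding Neumann data on $J_2\cup J_4$ determine a potential of class $C^{2,\alpha}(\overline D)$, $\alpha>0$. It is thus enough to find four arcs in cyclic order with $E(x,y)=0$ on $(J_2\cup J_4)\times(J_1\cup J_3)$.

If $\Gamma_+$ and $\Gamma_-$ overlap, we take the arcs in the intersection.

Suppose next that the closures are disjoint. If $\overline{\Gamma_-}$ were contained in one component of $\partial D\setminus\overline{\Gamma_+}$, we would be in case (i). Hence there are four points in cyclic order which belong alternately to $\overline{\Gamma_+}$ and $\overline{\Gamma_-}$. We take small arcs of $\Gamma_+$ and $\Gamma_-$ near these points.

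Finally, let the sets be disjoint and $p\in\overline{\Gamma_+}\cap\overline{\Gamma_-}$. As in section \ref{sec4}, $Eh$ is flat at $p$ for all $h\in C_c^\infty(\Gamma_-)$. Choose a closed arc $K_1\subset\Gamma_-$. By Proposition \ref{key} there is a neighbourhood $V_1$ of $p$, disjoint from $K_1$, such that $E(x,y)=0$ on $(\Gamma_-\cap V_1)\times K_1$. Choose a closed arc $K_2\subset\Gamma_-\cap V_1$ and a corresponding neighbourhood $V_2\subset V_1$, and continue in this way. We obtain four disjoint closed arcs with $E(x,y)=0$ on $K_i\times K_j$ for all $i\ne j$, and we relabel them in cyclic order.
\end{proof}

The gap $\Sigma_2$ can be shrunk to a point, at the price of a mild singularity there.

\begin{prop}\label{finite}
Let $\Gamma_+,\Gamma_-\subset\partial D$ be disjoint open arcs with exactly one common endpoint $p$. For every $v\in C^\infty(\overline D)$ and every $m\in\N$ there is $\tilde v\in C^m(\overline D)$, $\tilde v\ne v$, with the same data as $v$. Moreover, there are $v_l\in C^\infty(\overline D)$, bounded in $C^m(\overline D)$, such that
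\[
\|\Phi_{v_l}-\Phi_v\|_{L^\infty(\Gamma_+)\to L^\infty(\Gamma_-)}\to0,\qquad\inf_l\|v_l-v\|_{L^\infty(D)}>0.
\]
\end{prop}

Thus these data determine every smooth potential, but no a priori bound on finitely many derivatives makes the determination stable.

\begin{proof}
We repeat the proof of Theorem \ref{plane}(i), with $I_\pm=\overline{\Gamma_\pm}$, $\Sigma_1=\partial D\setminus(I_+\cup I_-)$ and $\Sigma_2=\{p\}$. Let $d$ be the distance to $p$ and $k=m+3$.

For $\omega_2$ we take the multipole solution \eqref{multi} with $\mu=\delta_p$. By \eqref{green}, $\nabla^j\omega_2=O(d^{-1-j})$. For $\omega_1$ we take $u_{b_1}$, where $b_1\in C_c^\infty(\Sigma_1)$ is nonzero and $\Phi b_1$ vanishes to order $k$ at $p$. This imposes only finitely many linear conditions on $b_1$. By \eqref{taylor}, $\omega_1=O(d^{k+1})$.

It follows that $\nabla^jS=O(d^{k-j})$ for $1\le j\le k$, so $S\in C^{k-1}(\overline D)$. After multiplying $b_1$ by a small nonzero constant we have $S>0$ and $\tilde v\in C^m(\overline D)$, and the Dirichlet problem for $\tilde v$ is uniquely solvable. Also $\tilde v\ne v$, because $\{\omega_1,\omega_2\}\not\equiv0$ on $\Sigma_1$ as before.

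Let $u=u_f$ with $f\in C_c^\infty(\Gamma_+)$, so that $u=O(d)$. Normalize $S_1$ and $S_2$ as in \eqref{norm}, the point $p$ being omitted for $S_2$. Then
\[
\nabla S_1=O(d^{k+1}),\quad S_1=O(d^{k+2}),\quad\nabla S_2=O(d^{-1}),\quad S_2=O(1+|\log d|).
\]
Hence $\tilde u-u$ and its gradient tend to $0$ at $p$, and $\tilde u\in C^1(\overline D)$. The rest of the argument is unchanged, and $\tilde v$ has the same data as $v$.

For the last assertion, take smooth $v_l\to\tilde v$ in $C^m(\overline D)$. The difference of the solutions for $v_l$ and $\tilde v$ with the same boundary value $f$ solves a homogeneous Dirichlet problem whose right side is bounded by $C\|v_l-\tilde v\|_{L^\infty}\|f\|_{L^\infty}$. Its $C^1$ norm obeys the same bound, so $\Phi_{v_l}-\Phi_{\tilde v}\to0$ in the operator norm of $L^\infty(\partial D)$.
\end{proof}

We end by showing that contact between the two sets cannot be dispensed with in any dimension. The example adapts the separation of variables of \cite{DKN1} to a Euclidean domain with connected boundary.

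\begin{prop}\label{ball}
Let $D$ be a ball in $\R^n$, $n\ge2$, and let $\Gamma_+,\Gamma_-$ be open spherical caps with disjoint closures. There are distinct nonnegative potentials in $C^\infty(\overline D)$ with the same data.
\end{prop}

\begin{proof}
A M\"obius transformation maps $D$ onto a half-space and the two caps onto the parts $\{|x|<e^{-b}\}$ and $\{|x|>e^b\}\cup\{\infty\}$ of its boundary, for some $b>0$. With $t=\log|x|$, the set $\overline D$ minus two boundary points becomes conformal to $\R\times S^{n-1}_+$.

Let $\beta\in C_c^\infty(-b,b)$ be nonnegative and nonzero. By the conformal covariance of the Laplacian, there is a nonnegative $v_\beta\in C^\infty(\overline D)$ such that $-\Delta+v_\beta$ is transformed into
\[
-\partial_t^2-\Delta_\theta+\tfrac{(n-2)^2}{4}+\beta(t).
\]
The conformal factors do not depend on $\beta$. A smooth function on $\overline D$ which vanishes on $\partial D$ is transformed into a function which decays exponentially as $|t|\to\infty$.

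Expand in Dirichlet eigenfunctions of the hemisphere. Each mode is governed by an operator $-d^2/dt^2+\lambda^2+\beta$ with $\lambda>0$. For $t'<-b$ and $t>b$, its Green function is $e^{-\lambda(t-t')}/W_\beta(\lambda)$. Here $W_\beta(\lambda)$ is the Wronskian of the two solutions equal to $e^{\lambda t}$ for $t<-b$ and to $e^{-\lambda t}$ for $t>b$.

If $\beta$ is replaced by a small translate $\beta(\cdot-c)$, these solutions are translated and multiplied by $e^{\lambda c}$ and $e^{-\lambda c}$. So $W_\beta$ does not change. The Green functions of $v_\beta$ and $v_{\beta(\cdot-c)}$ therefore agree when one argument lies in $\{t>b\}$ and the other in $\{t<-b\}$. Taking normal derivatives in both arguments, we obtain \eqref{data}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AU} H. Ammari, G. Uhlmann, \emph{Reconstruction of the potential from partial Cauchy data for the Schr\"odinger equation}, Indiana Univ. Math. J. 53 (2004), 169--183.

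\bibitem{AN} C. Athorne, J. J. C. Nimmo, \emph{On the Moutard transformation for integrable partial differential equations}, Inverse Problems 7 (1991), 809--826.

\bibitem{B} A. L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. 16 (2008), 19--33.

\bibitem{BU} A. L. Bukhgeim, G. Uhlmann, \emph{Recovering a potential from partial Cauchy data}, Comm. Partial Differential Equations 27 (2002), 653--668.

\bibitem{DKN1} T. Daud\'e, N. Kamran, F. Nicoleau, \emph{Non-uniqueness results for the anisotropic Calder\'on problem with data measured on disjoint sets}, Ann. Inst. Fourier 69 (2019), 119--170.

\bibitem{DKN2} T. Daud\'e, N. Kamran, F. Nicoleau, \emph{On the hidden mechanism behind non-uniqueness for the anisotropic Calder\'on problem with data on disjoint sets}, Ann. Henri Poincar\'e 20 (2019), 859--887.

\bibitem{DF} H. Donnelly, C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988), 161--183.

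\bibitem{GT} C. Guillarmou, L. Tzou, \emph{Calder\'on inverse problem with partial data on Riemann surfaces}, Duke Math. J. 158 (2011), 83--120.

\bibitem{H} L. H\"ormander, \emph{Uniqueness theorems for second order elliptic differential equations}, Comm. Partial Differential Equations 8 (1983), 21--64.

\bibitem{IUY1} O. Yu. Imanuvilov, G. Uhlmann, M. Yamamoto, \emph{The Calder\'on problem with partial data in two dimensions}, J. Amer. Math. Soc. 23 (2010), 655--691.

\bibitem{IUY2} O. Yu. Imanuvilov, G. Uhlmann, M. Yamamoto, \emph{Inverse boundary value problem by measuring Dirichlet data and Neumann data on disjoint sets}, Inverse Problems 27 (2011), 085007.

\bibitem{I} V. Isakov, \emph{On uniqueness in the inverse conductivity problem with local data}, Inverse Probl. Imaging 1 (2007), 95--105.

\bibitem{KS} C. E. Kenig, M. Salo, \emph{Recent progress in the Calder\'on problem with partial data}, Contemp. Math. 615 (2014), 193--222.

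\bibitem{KSU} C. E. Kenig, J. Sj\"ostrand, G. Uhlmann, \emph{The Calder\'on problem with partial data}, Ann. of Math. 165 (2007), 567--591.

\bibitem{KT} H. Koch, D. Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. 54 (2001), 339--360.

\bibitem{Kr} Ju. P. Krasovski\u{\i}, \emph{Isolation of singularities of the Green's function}, Math. USSR Izv. 1 (1967), 935--966.

\bibitem{LO} M. Lassas, L. Oksanen, \emph{An inverse problem for a wave equation with sources and observations on disjoint sets}, Inverse Problems 26 (2010), 085012.

\bibitem{LR} G. Lebeau, L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{LU} J. M. Lee, G. Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. 42 (1989), 1097--1112.

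\bibitem{N} R. G. Novikov, \emph{Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$}, Funct. Anal. Appl. 22 (1988), 263--272.

\bibitem{NS} R. G. Novikov, M. Santacesaria, \emph{A global stability estimate for the Gel'fand-Calder\'on inverse problem in two dimensions}, J. Inverse Ill-Posed Probl. 18 (2010), 765--785.

\bibitem{NT} R. G. Novikov, I. A. Taimanov, \emph{Darboux--Moutard transformations and Poincar\'e--Steklov operators}, Proc. Steklov Inst. Math. 302 (2018), 315--324.

\bibitem{O} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{RS} A. R\"uland, M. Salo, \emph{Quantitative Runge approximation and inverse problems}, Int. Math. Res. Not. (2019), 6216--6234.

\bibitem{Si} J. Siciak, \emph{Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\mathbb C^n$}, Ann. Polon. Math. 22 (1969), 145--171.

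\bibitem{SU} J. Sylvester, G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987), 153--169.

\end{thebibliography}

\end{document}
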